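\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbC}{\mathbb C}
\newcommand{\bbG}{\mathbb G}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\frg}{\mathfrak g}
\newcommand{\frb}{\mathfrak b}
\newcommand{\frt}{\mathfrak t}
\newcommand{\fru}{\mathfrak u}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\lc}{\operatorname{lc}}
\newcommand{\ct}{\operatorname{ct}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Conv}{\operatorname{Conv}}
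\newcommand{\ext}{{\textstyle\bigwedge}}

\begin{document}

\title{Tensor product saturation for regular weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that tensor invariants of four or more regular dominant weights are saturated for every simple group not of type $B$ or $C$, in particular for all exceptional groups. For three weights we prove the conjecture of Kapovich and Millson on nonsingular triples for these groups when all coordinates are at least $2$. In types $B$ and $C$ both statements are reduced to Kostant's conjecture on $V_\rho\otimes V_\rho$. The main tool is an inequality between tensor product multiplicities, valid in every type, which is obtained from differential forms on a maximal unipotent subgroup.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}
A tensor product of irreducible representations of a semisimple group may have no invariant vector and acquire one when all highest weights are multiplied by the same integer. The existence of an invariant after such a dilation is decided by finitely many linear inequalities, cf.\ \cite{KLM}. The saturation problem asks when the dilation is unnecessary.

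Let $G$ be a simply connected semisimple group over $\bbC$ with weight lattice $X$, root lattice $Q$ and dominant weights $X_+$. Let $\rho$ be the half sum of the positive roots. A weight $\la\in X_+$ is \emph{regular} if $\la-\rho\in X_+$. We write $V_\la$ for the irreducible representation of highest weight $\la$, and $[E:V_\la]$ for its multiplicity in a representation $E$. For $\la_\bullet=(\la_1,\ldots,\la_n)\in X_+^n$ put
\[m(\la_\bullet)=\dim\,(V_{\la_1}\otimes\ldots\otimes V_{\la_n})^G.\]
We call $\la_\bullet$ \emph{admissible} if $\la_1+\ldots+\la_n\in Q$ and $m(N\la_\bullet)\neq0$ for some $N\geq1$. This is necessary for $m(\la_\bullet)\neq0$, but it is not sufficient for $\mathrm{Sp}_4$ or for $G_2$. Kapovich and Millson conjectured that it is sufficient for triples of regular weights, whatever the type of $G$ \cite[Conjecture 1.4 (2)]{KM1}. We study this question for any number of weights.

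\begin{thm}\label{mainthm}
Assume that $G$ has no simple factor of type $B_r$ or $C_r$ with $r\geq3$. Let $\la_\bullet$ be an admissible $n$-tuple of regular weights.\smallskip\\
\emph{(i)} If $n\geq4$, then $m(\la_\bullet)\neq0$.\smallskip\\
\emph{(ii)} If $n=3$ and $\la_j-2\rho\in X_+$ for $j=1,2,3$, then $m(\la_\bullet)\neq0$.
\end{thm}

In particular, an admissible regular triple satisfies $m(d\la_\bullet)\neq0$ for every $d\geq2$.

For triples, saturation holds without any regularity assumption in type $A$ by Knutson and Tao \cite{KT}, and in type $D$ by the recent preprint \cite{OAI}. The groups $\mathrm{Sp}_4$ and $G_2$ are treated in \cite{KM1}. For $F_4$, $E_6$, $E_7$ and $E_8$, Kapovich and Millson show that an admissible triple has an invariant after dilation by $144$, $36$, $144$ and $3600$ respectively \cite{KM2}, and that no dilation is needed in some translate of the cone of admissible triples \cite[Theorem 1.2]{KM1}. Theorem \ref{mainthm} needs no dilation and applies up to the boundary of that cone. Its proof does not distinguish between the simply laced groups and $F_4$.

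The theorem falls short of the full conjecture in two respects. Triples in which some coordinate equals $1$ are not covered. Moreover, the proof uses Kostant's conjecture that $V_\rho\otimes V_\rho$ contains $V_\eta$ for every dominant $\eta\leq2\rho$. This is known for the groups in the theorem, in the exceptional types by a computer calculation reported in \cite{CKM} (cf.\ Appendix \ref{kostapp}). It is the only point at which the type of $G$ matters, so both assertions hold for $B_r$ and $C_r$ whenever Kostant's conjecture does.

The proof has two steps. In the first, the Weyl character formula converts an invariant for $N\la_\bullet$ into a small constituent of $\bigotimes_jV_{\la_j-\rho}$. By Kostant's conjecture this constituent occurs in $V_\rho^{\otimes(n-2)}$. In the second step the shift by $\rho$ is undone by the following inequality, which holds for every $G$.

\begin{thm}[Shift inequality]\label{shiftthm}
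For all $\la,\mu,\nu\in X_+$,
\[[V_\la\otimes V_\mu\otimes V_\rho:V_\nu]\;\leq\;\dim(V_\rho)\cdot[V_{\la+\rho}\otimes V_{\mu+\rho}:V_{\nu+\rho}].\]
\end{thm}

The numbers on the left are the structure constants of signature quantization \cite{GR}, that is, of Hall--Littlewood polynomials at $t=-1$. In type $A$, the theory of Hall polynomials \cite[Chapters II, III]{Mac} shows that the left side vanishes if the right side does. That argument is not available in general, since a Hall--Littlewood structure constant can be nonzero when the tensor product multiplicity is zero \cite{KLM}.

We bound the left side by the dimension of a space of polynomial differential forms on a maximal unipotent subgroup. We then show that the leading exponent of each such form is a lattice point of the Berenstein--Zelevinsky polytope \cite{BZ2} which computes the right side.

The paper is organized as follows. In \S\ref{conesec} we recall the polyhedral description of tensor product multiplicities. Section \ref{formsec} treats the leading exponents of differential forms, and Theorem \ref{shiftthm} is deduced in \S\ref{shiftsec}. The character computation is done in \S\ref{contrsec}, and Theorem \ref{mainthm} is proved in \S\ref{satsec}. Appendix \ref{kostapp} contains what we need about tensor powers of $V_\rho$.

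\section{The String Cone}\label{conesec}
In \S\ref{conesec}--\S\ref{contrsec} the type of $G$ is arbitrary. Fix a Borel subgroup $B=TU$ with Lie algebra $\frb=\frt\oplus\fru$. Let $\al_1,\ldots,\al_r$ be the simple roots, $s_i\in W$ the simple reflections, $e_i\in\fru$ simple root vectors and $x_i(t)=\exp(te_i)$. We write $\eta\leq\la$ if $\la-\eta$ is a sum of simple roots. Put $\ell=\dim U$, so that $\dim V_\rho=2^\ell$.

Let $\Om=\bigoplus_p\Om^p$ be the algebra of polynomial differential forms on $U$; thus $\Om^0=\bbC[U]$. A form has \emph{weight} $\beta$ if pullback along $u\mapsto huh^{-1}$ multiplies it by $\beta(h)$ for all $h\in T$. Weight spaces are indicated by a subscript. Denote by $L_x$ and $R_x$ left and right multiplication by $x\in U$.

\begin{dfn}
For $\la,\mu\in X_+$, let $\Om(\la,\mu)=\bigoplus_p\Om^p(\la,\mu)$ be the space of forms $\om$ such that, for all $i$,
\[\deg_t L_{x_i(t)}^*\om\leq\langle\la,\al_i^\vee\rangle\qquad\text{and}\qquad\deg_t R_{x_i(t)}^*\om\leq\langle\mu,\al_i^\vee\rangle.\]
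Here $t$ is a parameter, and the pullbacks are regarded as elements of $\Om[t]$.
\end{dfn}

Pullback commutes with $d$ and with the wedge product. Hence
\begin{equation}\label{closed}
d\,\Om(\la,\mu)\subset\Om(\la,\mu),\qquad \Om(\la,\mu)\wedge\Om(\la',\mu')\subset\Om(\la+\la',\mu+\mu').
\end{equation}

Fix a reduced expression $w_0=s_{i_1}\cdots s_{i_\ell}$ of the longest element. The map
\[\pi:\bbG_m^\ell\longrightarrow U,\qquad(t_1,\ldots,t_\ell)\longmapsto x_{i_1}(t_1)\cdots x_{i_\ell}(t_\ell)\]
is an open immersion \cite[Theorem 1.2]{FZ}. We identify $\bbC^\ell$ with the span of the forms $dt_k/t_k$. For $\om\in\Om$ there is then a unique finite expansion
\[\pi^*\om=\sum_{a\in\bbZ^\ell}t^a\om_a,\qquad\om_a\in\ext\bbC^\ell.\]

\begin{dfn}
Let $\om\neq0$. Its \emph{leading exponent} $v(\om)$ is the lexicographically largest $a$ with $\om_a\neq0$. Its \emph{leading coefficient} is $\lc(\om)=\om_{v(\om)}$.
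\end{dfn}

The following properties are immediate.\smallskip\\
(a) If $\lc(\om)\wedge\lc(\om')\neq0$, then this is the leading coefficient of $\om\wedge\om'$, and $v(\om\wedge\om')=v(\om)+v(\om')$.\smallskip\\
(b) If $f$ is a function with $v(f)\neq0$, then $v(df)=v(f)$, and $\lc(df)$ is a nonzero multiple of the vector $v(f)\in\bbC^\ell$.\smallskip\\
(c) If $\om$ has weight $\beta$ and $a=v(\om)$, then $\sum_ka_k\al_{i_k}=\beta$.\smallskip

Consider the lattice $M=\bbZ^\ell\times X\times X$ and its subset
\[\Ga=\{(v(f),\la,\mu)\;|\;\la,\mu\in X_+,\ 0\neq f\in\Om^0(\la,\mu)\}.\]
Let $\varpi_i^\vee$ be the fundamental coweights. By a \emph{trail form} we mean a linear form on $\bbR^\ell$ of the shape
\begin{equation}\label{trail}
a\longmapsto\frac12\sum_{k=1}^\ell\langle\al_{i_k},\gamma_{k-1}+\gamma_k\rangle\,a_k,
\end{equation}
where $\gamma_0,\ldots,\gamma_\ell$ are coweights with $\gamma_{k-1}-\gamma_k\in\bbZ\al_{i_k}^\vee$ for all $k$, and with $\gamma_0=\varpi_i^\vee$, $\gamma_\ell=w_0s_i\varpi_i^\vee$ for some $i$.

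\begin{thm}[\cite{BZ2}]\label{bzthm}
\emph{(i)} One has $\Ga=\sigma\cap M$ for a rational polyhedral cone $\sigma\subset M_\bbR$. This cone is defined by finitely many inequalities on $(a,\la,\mu)$, each of one of the kinds
\[\tau(a)\geq0,\qquad\langle\la,\al_i^\vee\rangle\geq\theta(a),\qquad\langle\mu,\al_i^\vee\rangle\geq\theta(a),\]
where $\tau$ is a trail form and $\theta$ is a linear form.\smallskip\\
\emph{(ii)} For $\la,\mu,\nu\in X_+$, the multiplicity $[V_\la\otimes V_\mu:V_\nu]$ is the number of $a\in\bbZ^\ell$ with $(a,\la,\mu)\in\Ga$ and $\sum_ka_k\al_{i_k}=\la+\mu-\nu$.
\end{thm}

\begin{rmk}
This is \cite[Theorem 2.3]{BZ2} together with its interpretation in \cite[\S3]{BZ2}, which is given in terms of the dual canonical basis $\mathbf B$ of $\bbC[U]$; see also \cite{Li}. We recall the translation. Each $\Om^0(\la,\mu)$ is spanned by a subset of $\mathbf B$. Put $\partial_if=\frac{d}{dt}L_{x_i(t)}^*f|_{t=0}$. The string of $b\in\mathbf B$ is obtained by applying to $b$ the largest power of $\partial_{i_1}$ which does not kill it, then the largest such power of $\partial_{i_2}$, and so on, and recording the exponents. The process ends with a nonzero constant. The coefficient of $t^a$ in $\pi^*b$ is a positive multiple of $(\partial_{i_\ell}^{a_\ell}\cdots\partial_{i_1}^{a_1}b)(1)$, so the string of $b$ equals $v(b)$, as observed by Kaveh \cite{Ka}. Distinct elements of $\mathbf B$ have distinct strings, so it suffices to take $f\in\mathbf B$ in the definition of $\Ga$.

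The inequalities of the first kind cut out the set of all strings \cite[Theorem 3.10]{BZ2}, and the others express the condition $b\in\Om^0(\la,\mu)$. The sequences $\gamma_k$ used in \cite{BZ2} satisfy further conditions, which we do not need.
\end{rmk}

Put $\rho_0=\rho$ and $\rho_k=s_{i_k}\rho_{k-1}$, and define
\[c=(c_1,\ldots,c_\ell),\qquad c_k=\langle\rho_{k-1},\al_{i_k}^\vee\rangle\geq1.\]

\begin{lem}\label{centerlem}
\emph{(i)} The point $z_0=(c,\rho,\rho)$ lies in $\Ga$.\smallskip\\
\emph{(ii)} Every trail form takes the value $1$ at $c$. In particular, $\sigma$ has nonempty interior.
\end{lem}
\begin{proof}
Let $y\in V_\rho$ be a lowest weight vector, and let $\xi\in V_\rho^*$ be the coordinate along the highest weight line. Then $f(u)=\xi(uy)$ lies in $\Om^0(\rho,\rho)$, because $\xi\circ e_i^2=0$ and $e_i^2y=0$. Let $\xi_k$ be a coordinate along the line of extremal weight $\rho_k$. The polynomial $\xi_{k-1}\circ x_{i_k}(t)$ has degree $c_k$, and its top coefficient is a nonzero multiple of $\xi_k$. Since $\xi_\ell(y)\neq0$, we get $v(f)=c$. This gives (i).

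For (ii), note that $\rho_{k-1}-\rho_k=c_k\al_{i_k}$, and that $\rho_{k-1}+\rho_k$ vanishes on $\al_{i_k}^\vee$. Therefore
\[\langle\rho_{k-1},\gamma_{k-1}\rangle-\langle\rho_k,\gamma_k\rangle=\tfrac12\langle\al_{i_k},\gamma_{k-1}+\gamma_k\rangle\,c_k.\]
Summing over $k$, we find that the value of \eqref{trail} at $c$ is
\[\langle\rho,\varpi_i^\vee\rangle-\langle w_0\rho,w_0s_i\varpi_i^\vee\rangle=\langle\rho,\al_i^\vee\rangle=1.\]
Hence $(c,N\rho,N\rho)$ satisfies all defining inequalities of $\sigma$ strictly when $N$ is large.
\end{proof}

\section{The Leading Exponent of a Differential Form}\label{formsec}
The set $\Ga$ was defined by functions. We show that, after a shift by $\rho$, it also contains the leading exponents of all forms.

\begin{thm}\label{formthm}
If $\om\in\Om^p(\la,\mu)$ is nonzero, then $(v(\om),\la+\rho,\mu+\rho)\in\Ga$.
\end{thm}

The geometric background is that string cones give toric degenerations \cite{Ca}, and that the weights of the forms on a normal affine toric variety lie in its weight cone \cite{Da}. The proof below uses neither fact. We wedge $\om$ with differentials of functions until it has top degree, and we choose these functions separately for each facet of $\sigma$.

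Let $\vol\in\Om^\ell$ be a nonzero form which is invariant under left and right translations. It exists because $U$ is unipotent.

\begin{lem}\label{vollem}
One has $v(\vol)=c$.
\end{lem}
\begin{proof}
Trivialize the tangent bundle of $U$ by right translations. Then $\pi^*\vol=D(t)\,dt_1\wedge\ldots\wedge dt_\ell$, where
\[D(t)=e_{i_1}\wedge x_{i_1}(t_1)\Bigl(e_{i_2}\wedge x_{i_2}(t_2)\bigl(\cdots(e_{i_\ell}\wedge x_{i_\ell}(t_\ell)\cdot1)\cdots\bigr)\Bigr)\;\in\;\ext^\ell\fru\simeq\bbC,\]
and $U$ acts on $\ext\fru$ by the adjoint action. As $\pi$ is an open immersion, $D$ has no zero on $\bbG_m^\ell$, so it is a scalar multiple of a monomial. It is therefore enough to show that the coefficient of $\prod_kt_k^{c_k-1}$ is nonzero. Up to a positive factor this coefficient is $y_1$, where
\[y_{\ell+1}=1,\qquad y_k=e_{i_k}\wedge\ad(e_{i_k})^{c_k-1}y_{k+1}.\]

Let $w_k=s_{i_k}\cdots s_{i_\ell}$, with $w_{\ell+1}=1$, and let $\Phi_k$ be the set of positive roots $\al$ with $w_k^{-1}\al<0$. We claim that $y_k$ is a nonzero multiple of the wedge product of the root vectors belonging to $\Phi_k$. Assume this for $k+1$, and put $i=i_k$. Then $\al_i\notin\Phi_{k+1}$. If $\al\in\Phi_{k+1}$ and $\al-\al_i$ is a root, then $\al-\al_i\in\Phi_{k+1}$. So $y_{k+1}\in\ext\frg$ is a lowest weight vector for the copy of $\mathfrak{sl}_2$ attached to $\al_i$. Its weight is $\rho-w_{k+1}\rho=\rho+\rho_k$, which takes the value $1-c_k$ on $\al_i^\vee$. Hence $\ad(e_i)^{c_k-1}y_{k+1}$ is a nonzero multiple of the translate of $y_{k+1}$ by a representative of $s_i$. The claim follows from $\Phi_k=\{\al_i\}\sqcup s_i\Phi_{k+1}$.
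\end{proof}

\begin{lem}\label{facetlem}
Let $\varphi:M\to\bbZ$ be a surjective linear form which is nonnegative on $\sigma$ and vanishes on a facet of $\sigma$. Then there are $z_1,\ldots,z_\ell\in\Ga$ whose components in $\bbZ^\ell$ form a basis of $\bbQ^\ell$, and such that
\[\varphi(z_1)+\ldots+\varphi(z_\ell)\leq\varphi(z_0).\]
\end{lem}
\begin{proof}
Let $F$ be the facet. Since $\Ga=\sigma\cap M$, the set $F\cap\Ga$ spans $\ker(\varphi_\bbQ)$.\smallskip\\
\emph{Case} (i): \emph{$\varphi$ does not factor through the projection $M\to\bbZ^\ell$.}\smallskip\\
Then $\ker(\varphi_\bbQ)$ maps onto $\bbQ^\ell$, and all $z_k$ can be chosen in $F\cap\Ga$. The left side is $0$, and $\varphi(z_0)\geq0$ by Lemma \ref{centerlem} (i).\smallskip\\
\emph{Case} (ii): \emph{$\varphi$ factors through $M\to\bbZ^\ell$.}\smallskip\\
As $\sigma$ has nonempty interior, a positive multiple of $\varphi$ occurs in any finite system of inequalities defining $\sigma$. So $\varphi$ is a positive multiple of a trail form, and the integer $\varphi(z_0)$ is at least $1$ by Lemma \ref{centerlem} (ii). Choose $z_2,\ldots,z_\ell\in F\cap\Ga$ projecting to a basis of the hyperplane $\varphi=0$ in $\bbQ^\ell$. To obtain $z_1$, take any point of $M$ on which $\varphi$ equals $1$, and add a large multiple of a lattice point in the relative interior of $F$. The sum satisfies all facet inequalities, so it lies in $\Ga$. The left side is then $1$.
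\end{proof}

\begin{proof}[Proof of Theorem \ref{formthm}]
Put $z=(v(\om),\la+\rho,\mu+\rho)\in M$. By Theorem \ref{bzthm} (i) it suffices to prove $\varphi(z)\geq0$ for every $\varphi$ as in Lemma \ref{facetlem}. Write the points given by that lemma as
\[z_k=(v(f_k),\la_k,\mu_k),\qquad 0\neq f_k\in\Om^0(\la_k,\mu_k).\]
The vectors $v(f_k)$ form a basis of $\bbC^\ell$. So there is a subset $J\subset\{1,\ldots,\ell\}$ with $\ell-p$ elements such that $\lc(\om)\wedge\bigwedge_{k\in J}v(f_k)\neq0$. Define $h\in\bbC[U]$ by
\[\om\wedge\bigwedge_{k\in J}df_k=h\cdot\vol.\]
By properties (a), (b) of \S\ref{conesec} and Lemma \ref{vollem}, we have $h\neq0$ and
\[v(\om)+\sum_{k\in J}v(f_k)=v(h)+c.\]
By \eqref{closed} and the invariance of $\vol$, the function $h$ lies in $\Om^0(\la',\mu')$, where $\la'=\la+\sum_{k\in J}\la_k$ and $\mu'=\mu+\sum_{k\in J}\mu_k$. Thus $z'=(v(h),\la',\mu')$ lies in $\Ga$, and
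\[z+\sum_{k\in J}z_k=z'+z_0.\]
Since $\varphi$ is nonnegative on $\Ga$, we conclude that $\varphi(z)\geq\varphi(z_0)-\sum_{k=1}^\ell\varphi(z_k)\geq0$.
\end{proof}

\begin{cor}\label{dimcor}
Let $\la,\mu,\nu\in X_+$ and $\beta=\la+\mu+\rho-\nu$. Then
\[\dim\Om^p(\la,\mu)_\beta\;\leq\;\binom{\ell}{p}\,[V_{\la+\rho}\otimes V_{\mu+\rho}:V_{\nu+\rho}].\]
\end{cor}
\begin{proof}
Filter $\Om^p(\la,\mu)_\beta$ by the leading exponent. The leading coefficient embeds each graded piece into $\ext^p\bbC^\ell$. By Theorem \ref{formthm} and property (c), every exponent $a$ which occurs satisfies $(a,\la+\rho,\mu+\rho)\in\Ga$ and
\[\sum_ka_k\al_{i_k}=\beta=(\la+\rho)+(\mu+\rho)-(\nu+\rho).\]
Now apply Theorem \ref{bzthm} (ii).
\end{proof}

\section{The Shift Inequality}\label{shiftsec}
We pass from highest weight vectors to forms. The link is Kostant's description of $V_\rho$ by the spin representation of $\frg$, cf.\ \cite{Ko}.

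\begin{lem}\label{spinlem}
The $B$-module $V_\rho^{\oplus2^r}$ has a filtration whose associated graded module is $(\ext\fru^*\otimes\bbC_\rho)^{\oplus2^r}$.
\end{lem}
\begin{proof}
Let $C$ be the Clifford algebra of the Killing form of $\frg$. The adjoint representation lifts to a Lie algebra homomorphism $q:\frg\to C$, with values in the span of the commutators of generators, such that $q(x)y-yq(x)=\ad(x)y$ for $y\in C$. Let $\frg$ act on $S=C/C\fru$ by left multiplication through $q$.

The adjoint action of $B$ also descends to $S$. It preserves the filtration by degree, whose associated graded module is $\ext(\frg/\fru)$. The submodule $\frb/\fru\subset\frg/\fru$ is trivial of dimension $r$, with quotient $\frg/\frb\simeq\fru^*$. So for the adjoint action $S$ has a filtration with associated graded module $(\ext\fru^*)^{\oplus2^r}$.

We compare the two actions. No positive root is an adjoint weight of $S$, so $q(\fru)\subset C\fru$. For $x\in\frt$, the element $q(x)$ is a linear combination of commutators in $C$ of opposite root vectors. It is therefore congruent to a scalar $\delta(x)$ modulo $C\fru$. From $q(x)y=\ad(x)y+yq(x)$ we see that the action of $\frb$ through $q$ is the adjoint action twisted by $\delta$. The character of the $\frg$-module $S$ is thus $2^re^\delta\prod_{\al>0}(1+e^{-\al})$. It is $W$-invariant, which forces $\delta=\rho$. By the Weyl character formula, $S\simeq V_\rho^{\oplus2^r}$.
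\end{proof}

\begin{lem}\label{embedlem}
Let $\la,\mu,\nu\in X_+$. The space of $U$-invariant vectors of weight $\nu-\rho$ in $V_\la\otimes V_\mu\otimes\ext\fru^*$ embeds into $\Om(\la,\mu)_{\la+\mu+\rho-\nu}$.
\end{lem}
\begin{proof}
Let $\xi:V_\la\otimes V_\mu\otimes\ext\fru^*\to\ext\fru^*$ be the contraction with the highest weight coordinates of $V_\la$ and $V_\mu$. For a vector $y$ as in the statement, put
\[F(u)=\xi\bigl((u\otimes1\otimes1)y\bigr),\qquad u\in U.\]
Let $\om\in\Om$ be the form which corresponds to $F$ when the tangent bundle of $U$ is trivialized by left translations. In this trivialization $L_x^*\om$ corresponds to $u\mapsto F(xu)$, and $R_x^*\om$ corresponds to $u\mapsto x\cdot F(ux)$. Using the invariance of $y$ for the second formula, we have
\[F(xu)=\xi\bigl((xu\otimes1\otimes1)y\bigr),\qquad x\cdot F(ux)=\xi\bigl((u\otimes x^{-1}\otimes1)y\bigr).\]
The highest weight coordinate of $V_\la$ vanishes on the image of $e_i^k$ for $k>\langle\la,\al_i^\vee\rangle$, and likewise for $V_\mu$. Taking $x=x_i(t)$ gives $\om\in\Om(\la,\mu)$. The $U$-translates of these two coordinates span $V_\la^*$ and $V_\mu^*$. So the second formula shows that $F=0$ only if $y=0$.

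Finally, for $h\in T$ the pullback of $\om$ under conjugation by $h$ corresponds to $u\mapsto h^{-1}\cdot F(huh^{-1})$. Since
\[(h^{-1}\otimes1\otimes1)y=(\rho-\nu)(h)\,(1\otimes h\otimes h)y,\]
this function equals $(\la+\mu+\rho-\nu)(h)\,F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{shiftthm}]
The multiplicity of $V_\nu$ in a $G$-module is the dimension of its space of $U$-invariants of weight $\nu$, and this space is a left exact functor of the underlying $B$-module. Tensor the filtration of Lemma \ref{spinlem} with $V_\la\otimes V_\mu$, and divide the resulting inequality by $2^r$. With Lemma \ref{embedlem} we obtain
\[[V_\la\otimes V_\mu\otimes V_\rho:V_\nu]\;\leq\;\dim\,(V_\la\otimes V_\mu\otimes\ext\fru^*)^U_{\nu-\rho}\;\leq\;\dim\Om(\la,\mu)_{\la+\mu+\rho-\nu}.\]
By Corollary \ref{dimcor}, summed over $p$, this is at most $2^\ell\,[V_{\la+\rho}\otimes V_{\mu+\rho}:V_{\nu+\rho}]$.
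\end{proof}

\begin{cor}\label{manycor}
For $n\geq2$ and $\mu_1,\ldots,\mu_n\in X_+$,
\[\dim\,\bigl(V_{\mu_1}\otimes\ldots\otimes V_{\mu_n}\otimes V_\rho^{\otimes(n-2)}\bigr)^G\;\leq\;2^{(n-2)\ell}\,m(\mu_1+\rho,\ldots,\mu_n+\rho).\]
\end{cor}
\begin{proof}
For $n=2$ the two sides are equal, because $-w_0\rho=\rho$. For $n\geq3$, decompose $V_{\mu_1}\otimes V_{\mu_2}\otimes V_\rho$ into irreducibles. By induction and Theorem \ref{shiftthm}, the left side is at most
\[2^{(n-2)\ell}\sum_{\nu\in X_+}[V_{\mu_1+\rho}\otimes V_{\mu_2+\rho}:V_{\nu+\rho}]\;m(\nu+\rho,\mu_3+\rho,\ldots,\mu_n+\rho).\]
The sum is the contribution of the regular constituents of $V_{\mu_1+\rho}\otimes V_{\mu_2+\rho}$ to $m(\mu_1+\rho,\ldots,\mu_n+\rho)$.
\end{proof}

\section{Removing the Dilation}\label{contrsec}
Let $Z=\Conv(W\rho)\subset X_\bbR$. Then $Z=-Z$, and a dominant $\eta\in X_\bbR$ lies in $kZ$ if and only if $k\rho-\eta$ is a nonnegative real combination of simple roots. For $\eta\in X_+$ and an integer $k\geq0$ it follows that
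\begin{equation}\label{order}
\eta\leq k\rho\quad\Longleftrightarrow\quad\eta\in kZ\ \text{ and }\ \eta\equiv k\rho\bmod Q.
\end{equation}

\begin{prop}\label{contrprop}
Let $n\geq3$, and let $\la_1,\ldots,\la_n\in X_+$ be regular. Let $\kappa\in X_+\cap kZ$ for an integer $k\geq0$. Assume that $V_{N\kappa}$ occurs in $\bigotimes_jV_{N\la_j}$ for some $N\geq1$. Then $E=\bigotimes_jV_{\la_j-\rho}$ contains some $V_\eta$ with $\eta\in(k+n-2)Z$.
\end{prop}

For $n=3$ and $k=0$ this is a qualitative relative of the formula of Coquereaux--Zuber \cite{CZ} and Etingof--Rains \cite{ER}, which expresses the volume of a Berenstein--Zelevinsky polytope through multiplicities. The proof lets a fixed auxiliary representation become negligible for large $N$, a device also found in \cite[\S2]{KLV} and \cite[Appendix B]{Ri}.

\begin{proof}
Tensor invariants are invariant sections of line bundles on a product of flag varieties, and can be raised to powers. So the assumption persists if $N$ is replaced by a multiple. Put $k'=k+n-2$, and take $N$ so large that
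\begin{equation}\label{large}
(k'+2/N)Z\cap X=k'Z\cap X.
\end{equation}

We work in the group ring $\bbZ[X]$. Let $\ct$ be the constant term, let $f\mapsto\bar f$ be the involution $e^\mu\mapsto e^{-\mu}$, and let $\chi_\mu$ be the character of $V_\mu$. Put $A=\sum_{w\in W}\operatorname{sgn}(w)e^{w\rho}$ and
\[I(f)=|W|^{-1}\ct(fA\bar A).\]
The value of $I$ on the character of a representation is the dimension of its invariants. Define additive maps $\psi$ and $\phi$ by
\[\psi(e^\mu)=e^{N\mu},\qquad\phi\Bigl(\sum_\mu a_\mu e^\mu\Bigr)=\sum_\mu a_{N\mu}e^\mu.\]
Then $\psi$ is a ring homomorphism, and $\ct(g\,\psi(f))=\ct(\phi(g)f)$ for all $f,g$. Put $P=\chi_{(N-1)\rho}$. The Weyl character formula gives
\[P=\bar P=\psi(A)/A,\qquad\chi_{N\la_j-\rho}=P\cdot\psi(\chi_{\la_j-\rho}).\]

Since $V_{N\la_j}$ is a summand of $V_{N\la_j-\rho}\otimes V_\rho$, the assumption implies
\[0<I\Bigl(\bar\chi_{N\kappa}\,\chi_\rho^n\prod_j\chi_{N\la_j-\rho}\Bigr)=|W|^{-1}\ct\bigl(g\cdot\psi(\chi_EA\bar A)\bigr)=I\bigl(\phi(g)\,\chi_E\bigr),\]
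where $\chi_E$ is the character of $E$ and $g=\bar\chi_{N\kappa}\,\chi_\rho^n\,P^{n-2}$. The support of $g$ lies in
\[\bigl(Nk+n+(n-2)(N-1)\bigr)Z=(Nk'+2)Z.\]
By \eqref{large}, the $W$-invariant element $\phi(g)$ is supported in $k'Z$. Hence it is an integral linear combination of the $\bar\chi_\eta$ with $\eta\in X_+\cap k'Z$. For at least one such $\eta$, the number $I(\bar\chi_\eta\chi_E)=[E:V_\eta]$ is nonzero.
\end{proof}

\section{The Saturation Theorem}\label{satsec}
We say that $G$ has \emph{property} (K) if $V_\eta$ occurs in $V_\rho\otimes V_\rho$ for every dominant $\eta\leq2\rho$. The groups in Theorem \ref{mainthm} have this property by Theorem \ref{kostthm} below. So Theorem \ref{mainthm} follows from the next two statements.

\begin{thm}\label{fourthm}
Assume that $G$ has property \emph{(K)}. Let $n\geq4$, and let $\la_1,\ldots,\la_n\in X_+$ be regular with sum in $Q$. Put $E=\bigotimes_jV_{\la_j-\rho}$. The following are equivalent:\smallskip\\
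\emph{(i)} $m(N\la_\bullet)\neq0$ for some $N\geq1$.\smallskip\\
\emph{(ii)} $E$ contains some $V_\eta$ with $\eta\leq(n-2)\rho$.\smallskip\\
\emph{(iii)} $E\otimes V_\rho^{\otimes(n-2)}$ has a nonzero invariant.\smallskip\\
\emph{(iv)} $m(\la_\bullet)\neq0$.
\end{thm}
\begin{proof}
Assume (i). Proposition \ref{contrprop} with $\kappa=0$ and $k=0$ gives $V_\eta\subset E$ with $\eta\in(n-2)Z$. Since $2\rho\in Q$, we have
\[\eta\equiv\sum_j\la_j-n\rho\equiv(n-2)\rho\mod Q.\]
So (ii) holds by \eqref{order}. Assume (ii). As $n-2\geq2$, Lemma \ref{powerlem} below shows that $V_\eta$ occurs in the self-dual representation $V_\rho^{\otimes(n-2)}$. This gives (iii). Corollary \ref{manycor} shows that (iii) implies (iv), and (iv) trivially implies (i).
\end{proof}

\begin{rmk}
Property (K) is used only to pass from (ii) to (iii). For $\la_\bullet=(\eta+\rho,\rho,\rho,\rho)$, that implication is property (K) itself. For $n=3$ the implication is false, as the triple $(\rho,\rho,\rho)$ for $\mathrm{SL}_3$ shows. For this reason we shift triples twice.
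\end{rmk}

\begin{thm}\label{threethm}
Assume that $G$ has property \emph{(K)}. Let $\la_\bullet$ be an admissible triple with $\la_j-2\rho\in X_+$ for all $j$. Then $m(\la_\bullet)\neq0$.
\end{thm}
\begin{proof}
Put $E_1=\bigotimes_jV_{\la_j-\rho}$ and $E_2=\bigotimes_jV_{\la_j-2\rho}$.\smallskip\\
(1) \emph{The representation $E_2\otimes V_\rho^{\otimes2}$ has a nonzero invariant.}\smallskip\\
By Proposition \ref{contrprop} with $k=0$, there is $V_\kappa\subset E_1$ with $\kappa\in Z$. The weights $\la_j-\rho$ are regular, so we may apply the proposition to them, with this $\kappa$ and with $k=N=1$. We obtain $V_\eta\subset E_2$ with $\eta\in2Z$. Moreover $\eta\equiv\sum_j\la_j-6\rho\equiv2\rho\bmod Q$. Hence $\eta\leq2\rho$, and $V_\eta$ occurs in the self-dual representation $V_\rho^{\otimes2}$.\smallskip\\
(2) \emph{The representation $E_1\otimes V_\rho$ has a nonzero invariant.}\smallskip\\
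Apply Corollary \ref{manycor} to the four weights $(\la_1-2\rho,\la_2-2\rho,\la_3-2\rho,0)$, and use (1).\smallskip\\
(3) \emph{One has $m(\la_\bullet)\neq0$.}\smallskip\\
Apply Corollary \ref{manycor} to the three weights $(\la_1-\rho,\la_2-\rho,\la_3-\rho)$, and use (2).
\end{proof}

\appendix
\section{Tensor Powers of $V_\rho$}\label{kostapp}
Kostant conjectured that every semisimple group has property (K). The property holds for $G$ if it holds for each simple factor. We record the known cases.

\begin{thm}[\cite{BZ1}, \cite{CKM}, \cite{KM1}, \cite{OAI}]\label{kostthm}
Property \emph{(K)} holds in types $A_r$, $B_2$, $D_r$, $E_6$, $E_7$, $E_8$, $F_4$ and $G_2$.
\end{thm}

Type $A$ is due to Berenstein and Zelevinsky \cite{BZ1}. For each exceptional group, property (K) concerns the decomposition of a single tensor product; it has been verified by computer, as reported in \cite{CKM}. In every type, Chiriv\`i, Kumar and Maffei \cite{CKM} prove that $V_{d\eta}\subset V_{d\rho}\otimes V_{d\rho}$ for all dominant $\eta\leq2\rho$ and a suitable $d\geq1$. The factor $d$ is removed in type $B_2$ by \cite[Theorem 1.3]{KM1}, and in type $D$ by the saturation theorem of \cite{OAI}.

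\begin{lem}\label{powerlem}
Assume that $G$ has property \emph{(K)}, and let $k\geq2$. Then $V_\eta$ occurs in $V_\rho^{\otimes k}$ for every dominant $\eta\leq k\rho$.
\end{lem}
\begin{proof}
The case $k=2$ is property (K). Assume the assertion for $k$, and let $\eta\leq(k+1)\rho$ be dominant.

We first show that $\eta-\rho\in kZ$. The dominant part $Z_+$ of $Z$ consists of the points $\zeta=\rho-\sum_ib_i\al_i$ satisfying the $2r$ inequalities $b_i\geq0$ and $\langle\zeta,\al_i^\vee\rangle\geq0$. If $b_i=0$ at such a point, then $\langle\zeta,\al_i^\vee\rangle\geq1$. So at a vertex of $Z_+$ exactly one of the two inequalities is an equality for each $i$. The vertex is therefore $\zeta=\rho-\rho_J$ for a set $J$ of simple roots, where $\rho_J$ is the half sum of the positive roots in the span of $J$. Let $w_J$ be the longest element of the corresponding subgroup of $W$. The point
\[(k+1)\zeta-\rho=k\rho-(k+1)\rho_J\]
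lies on the segment from $k\rho$ to $kw_J\rho=k\rho-2k\rho_J$, and hence in $kZ$. By convexity $(k+1)Z_+-\rho\subset kZ$, as required.

Let $\eta'$ be the dominant conjugate of $\eta-\rho$. Then $\eta'\leq k\rho$ by \eqref{order}, so $V_{\eta'}$ occurs in $V_\rho^{\otimes k}$. Parthasarathy, Ranga Rao and Varadarajan \cite{PRV} showed that $V_\la\otimes V_\mu$ always contains the irreducible representation with extremal weight $\la+w_0\mu$. Thus $V_{\eta'}$ occurs in $V_\eta\otimes V_\rho$. Since $V_\rho$ is self-dual, $V_\eta$ occurs in $V_{\eta'}\otimes V_\rho$, and so in $V_\rho^{\otimes(k+1)}$.
\end{proof}

\end{document}
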